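\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}

\title[Rigidity of locally area minimizing cylinders]{Rigidity of locally area minimizing cylinders in 3-manifolds of nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Fischer-Colbrie and Schoen (\cite{FCS}, Remark 4) suggested that a complete $3$-manifold of nonnegative scalar curvature ought to be flat if it contains a torus or a cylinder which minimizes area in a suitable sense. Cai and Galloway \cite{CG} settled the case of the torus by means of a local theorem: if the torus minimizes area in one of its neighborhoods, then the metric is flat near it. They left the cylinder as a conjecture. The main result of this paper is the local theorem for the cylinder.

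\begin{theorem}
Let $(M,g)$ be a complete connected oriented $3$-manifold and let $\Si\subset M$ be a properly embedded cylinder. Let $0<\eps\le\infty$, and let $V_\eps$ be the set of points at distance less than $\eps$ from $\Si$. Suppose that the scalar curvature satisfies $S\ge0$ on $V_\eps$, and that one of the following holds.
\begin{itemize}
\item[(H)] $\Si$ is of least area in its homology class in $V_\eps$.
\item[(I)] $\Si$ is incompressible in $V_\eps$ and of least area in its isotopy class in $V_\eps$.
\end{itemize}
Then $V_\eps$ is flat.
\end{theorem}

No bound on the curvature or the injectivity radius is assumed, and (H) places no condition on the topology of $V_\eps$. If $V_\eps$ is a normal neighborhood of $\Si$, then incompressibility is automatic, and (I) is the hypothesis made for tori in \cite{CG}.

The closest earlier work is that of Chodosh, Eichmair and Moraru \cite{CEM}. They proved that $M$ is flat if $S\ge0$ on all of $M$ and $\Si$ is \emph{absolutely} area minimizing in $M$, that is, minimizing against all compact replacements, homologous or not. They obtained the same conclusion when $\Si$ is homologically minimizing in $M$ \emph{and incompressible}, and left open whether incompressibility can be dropped (\cite{CEM}, Theorem 3.2 and Remark 3.3). Theorem 1 with $\eps=\infty$ shows that it can; see Theorem 2 below. For finite $\eps$ the result is, to our knowledge, new in both cases. The method of \cite{CEM} develops that of Anderson and Rodr\'{\i}guez \cite{AR} and Liu \cite{Liu} for nonnegative Ricci curvature, and Hong and Wang \cite{HW} have carried it over to manifolds with boundary.

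The neighborhood in Theorem 1 cannot be allowed to become thin at infinity. Give $S^2$ a metric of nonnegative curvature which equals $dt^2+(1-t^4)^2d\theta^2$ for $|t|\le\frac15$. Let $M=S^2\times\R$, with coordinate $z$ on $\R$, and let $\Si=\{t=0\}$. Then $S>0$ at all points close to $\Si$ but not on it. The graphs
$$
t=s-4s^3z^2,\qquad 0\le s\le\tfrac1{10},\quad s|z|\le\tfrac1{10},
$$
are disjoint and cover the upper half of $V=\{20(1+|z|)\,|t|<1\}$. Their upward unit normals form a vector field which equals $\p_t$ on $\Si$. Its divergence is nonnegative, because $-t''=8s^3$ along each graph, while the warping contributes no less than $-4s^3/(1-s^4)$, and the slopes are below $\frac1{100}$. By symmetry and the divergence theorem, $\Si$ is of least area in its homology class in $V$.

Here is an outline of the proof. A perturbation as in \cite{Liu,CEM} produces a mean convex barrier which passes very close to $\Si$. We cannot control the topology of this barrier, and we do not try to. Instead we minimize among surfaces which cut \emph{across} the region between $\Si$ and the barrier. These have very small area, and stability forces them to be disks or annuli. An annulus stays close to $\Si$ (Lemma 2), and it leads to a splitting of the region. A disk is ruled out by an area bound (Lemma 3), which is the main new point. To prove that bound we show, using capillary surfaces, that a surface of small area with long boundary on $\Si$ gives rise to another one on a smaller scale.

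\medskip
All manifolds and metrics are smooth. Area or length is written $|\cdot|$, and $C,c$ denote positive constants which are universal unless stated otherwise. Hypothesis (H) means that adding to $\Si$ the boundary of a compactly supported integral $3$-current in $V_\eps$ does not decrease area. In (I), isotopies have compact support, and incompressible means $\pi_1$-injective. In either case $\Si$ is a stable minimal cylinder, so it is flat and totally geodesic (\cite{FCS}; \cite{CEM}, Lemma 2.3). After scaling, $\Si=(\R/\Z)\times\R$, and $z$ denotes the second coordinate. Essential closed curves on $\Si$ then have length at least $1$.

We shall use the following construction several times. Let $T$ be a cooriented, properly immersed surface in a connected manifold $B$, with $\p T\subset\p B$. Intersection with $T$ defines a homomorphism $\pi_1(B)\to\Z$, whose kernel gives the \emph{cover dual to $T$}. On this cover there is an integer valued function $v$ which jumps by one across the lifts of $T$. By the coarea formula, each set $\{v>i\}$ has perimeter at most $|T|$. If $T$ is connected and embedded, then each lift of $T$ bounds one of these sets.

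The two sides of $\Si$ are treated separately. In case (I), cut $M$ along $\Si$. In case (H), pass to the cover dual to $\Si$ and cut along one lift. Choose a side, let $t$ be the distance from $\Si$ on that side, and put $N=\{t<\eps\}$. Then $\p N=\Si$, except that in case (I) the boundary may also contain part of the other copy $\Si^-$ of $\Si$. For a set $E$ in a manifold with boundary, $P(E)$ denotes its perimeter in the interior and $E^\p$ its trace on the boundary. Points of $E^\p$ are called \emph{wet}, and the other boundary points \emph{dry}. By projecting to $M$ we see that (H) implies
\begin{equation}\label{trace}
|E^\p|\le P(E)\qquad\text{for all $E\subset N$ with compact closure.}
\end{equation}
The same inequality holds in any manifold which maps to $N$ by a local isometry taking boundary to boundary. To see this, push forward the characteristic function of $E$ and apply \eqref{trace} to the superlevel sets of the result.

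For a surface $F$ with Gauss curvature $K$, whose boundary has geodesic curvature $k$, put
$$
Q(f)=\int_F\bigl(|\nabla f|^2+Kf^2\bigr)+\int_{\p F}kf^2 .
$$
If $F$ is compact, then $Q(1)=2\pi\chi(F)$. The first two lemmas concern this form. Lemma 1 is a version of a familiar cutoff argument.

\begin{lemma}
Let $F$ be an oriented surface. Let $X\subset F$ be a compact connected set which meets $\p F$ and contains $m\ge0$ closed components of $\p F$. Suppose that the closed $\rho$-neighborhood of $X$ in $F$ is compact and has area $a$. Then there is a Lipschitz function $f\ge0$, supported in this neighborhood and equal to $1$ on $X$, such that
$$
Q(f)\le2\pi\min\{1,2-m\}+Ca/\rho^2 .
$$
\end{lemma}

\begin{proof}
We can make $\p F$ geodesic by conformal factors $e^{2\lambda_j}$, where the $\lambda_j$ are uniformly Lipschitz and supported in collars of width $1/j$. This changes $Q(f)$ by $\int\langle\nabla\lambda_j,\nabla f^2\rangle$, which tends to zero for bounded, uniformly Lipschitz $f$. After a further $C^2$ approximation we may thus assume that the double of $F$ is smooth.

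Enlarge the double of $X$ slightly to a smooth connected symmetric domain. Let $s$ be the distance from this domain, $X_s$ the sublevel sets of $s$, and $\ell(s)=|\p X_s|$. Each $X_s$ is connected and has genus at least $m-1$, so $\chi(X_s)\le\chi_0:=2\min\{1,2-m\}$. The Fiala--Hartman inequality (\cite{H}; \cite{SST}, Chapter 4) states that
$$
\ell'(s)\le2\pi\chi(X_s)-\int_{X_s}K
$$
in the sense of distributions. Take $f=\phi(s)$, where $\phi$ decreases from $1$ near $0$ to $0$ near $\rho/2$, and $\rho|\phi'|+\rho^2|\phi''|\le C$. On the double,
$$
\int Kf^2=-\int(\phi^2)'\Bigl(\int_{X_s}K\Bigr)ds\le2\pi\chi_0-\int(\phi^2)''\ell\,ds\le2\pi\chi_0+Ca/\rho^2 .
$$
Add $\int|\nabla f|^2\le Ca/\rho^2$ and divide by two.
\end{proof}

\begin{lemma}
There is $\eta_0>0$ with the following property. Let $F$ be a compact annulus of area $a$, with a boundary circle $\Gamma$ of length at least $1$. Suppose that $Q(f)\ge-\Lambda\int_Ff^2$ for all $f$, where $\Lambda\ge1$ and $\Lambda a\le\eta_0$. Then every point of $F$ lies within distance $C\sqrt a$ of $\Gamma$.
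\end{lemma}

\begin{proof}
Write the metric as $e^{2\lambda}$ times the product metric on $(\R/\Z)\times[0,L]$, with $\Gamma=(\R/\Z)\times\{0\}$. Below, gradients, integrals and measures refer to the product metric. We have $Q(f)=\int(|\nabla f|^2+\langle\nabla\lambda,\nabla f^2\rangle)$. For $b\in\R$ let $v_b=\min\{(\lambda-b)_+,1\}$, and test with $f=2-v_b$. Since $Q(f)=\int(1-2f)|\nabla v_b|^2$ and $1\le f\le2$, we get
$$
\int|\nabla v_b|^2\le4\Lambda a .
$$

Let $Z$ be a square of side $r=\min\{L,1\}$ with one side on $\Gamma$. Let $b$ be a median of $\lambda$ on $Z$, and put $Z_i=Z\cap\{\lambda>b+i\}$ for $i\ge0$. The function $v_{b+i}$ vanishes on half of $Z$. The Sobolev and trace inequalities for $W^{1,1}(Z)$, which are scale invariant, therefore give
$$
|Z_{i+1}|^{1/2}+|\Gamma\cap Z_{i+1}|\le C\int_Z|\nabla v_{b+i}|\le C(\Lambda a)^{1/2}|Z_i|^{1/2}.
$$
For small $\eta_0$ it follows that $|Z_i|\le e^{-10i}r^2$ and $|\Gamma\cap Z_i|\le Ce^{-5i}r$. Also $a\ge\frac12r^2e^{2b}$. Hence
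$$
\int_{\Gamma\cap Z}e^\lambda\le Cre^b\le C\sqrt a,\qquad \int_Ze^{4\lambda}\le Cr^2e^{4b}.
$$
If $L\ge1$, then $\Gamma\subset Z$, and the first inequality contradicts the assumption on the length of $\Gamma$. So $r=L$, and any $y\in F$ lies on the vertical midline of such a square. Consider the straight segments from $y$ to $\Gamma$ which make an angle of at most $\arctan\frac12$ with the vertical. By H\"older's inequality, their average length in $F$ is at most
$$
C\int_Z\frac{e^{\lambda(x)}}{|x-y|}\,dx\le Cre^b\le C\sqrt a.\qedhere
$$
\end{proof}

The next lemma takes the place of incompressibility in case (H). The use of capillary surfaces to study scalar curvature is due to Gromov \cite{G} and Li \cite{Li}. The nonlocal term in the functional below is modeled on the differential inequality for isoperimetric profiles \cite{BP}.

\begin{lemma}
Assume \eqref{trace}, with $\p N=\Si$, and let $R_0=\frac1{10}\min\{\eps,1\}$. There is a universal $\gamma>0$ such that every compact oriented surface, properly immersed in $N$ and bounded by a simple closed essential curve on $\Si$, has area greater than $\gamma R_0^2$.
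\end{lemma}

\begin{proof}
By a \emph{ball} of radius $R\le R_0$ we mean a manifold $B$, with a local isometry to $N$ taking $\p B$ to $\Si$, such that $B$ is the open metric ball of radius $R$ about a point $x\in\p B$ and the smaller closed balls about $x$ are compact. We write $B(r)$ for the concentric balls, and $D(r)\subset\p B$ for the Euclidean disk of radius $r\le R$ about $x$. Inequality \eqref{trace} holds in $B$.

For $|\mu|<1$ let $\cC_\mu(E)=P(E)-\mu|E^\p|$. We say that $E$ locally minimizes $\cC_\mu$ if it minimizes with respect to changes in a small neighborhood of each point. Such a set is bounded by a smooth embedded minimal surface $F$, which meets $\p B$ at the angle $\theta$ with $\cos\theta=\mu$ (\cite{T,DM}; see also \cite{CEL}). Since $\p B$ is totally geodesic, the second variation of $\cC_\mu$ with normal speed $f$ is (see \cite{Li})
\begin{equation}\label{second}
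Q(f)-\frac12\int_F(S+|A|^2)f^2 ,
\end{equation}
where $A$ is the second fundamental form of $F$.

We shall fix a large number $n\ge16$ and then a small $\gamma$. The constants $C,c$ depend on neither. Call a set $E_0$ in a ball of radius $R$ \emph{thin} if $P(E_0)\le\eta:=\gamma R^2$ and one of the following holds.
\begin{itemize}
\item[(a)] $E_0^\p$ fills half of $D(R/8)$.
\item[(b)] $E_0$ locally minimizes $\cC_{\mu_0}$ for some $\mu_0\in[-\frac12,\frac14]$, and $E_0^\p\cap D(R)$ is a Jordan domain of diameter $R/n$ with $x$ on its boundary.
\end{itemize}

Suppose that the lemma fails for a surface $T$. By continuity there is $x\in\Si$ such that each side of $\p T$ fills half of the disk of radius $R_0/8$ about $x$. Take the ball of radius $R_0$ about $x$ in $N$, pass to its cover dual to $T$, and restrict to the ball of radius $R_0$ about a lift of $x$. One of the sets $\{v>i\}$ is then thin of type (a).

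We claim that a thin set in a ball of radius $R$ gives rise to a thin set of type (b) in a ball of radius $R'\le R/10$, and that the images of the two centers are at most $R/4$ apart in $\Si$. The proof has four steps.

\smallskip
\emph{Step 1: a minimization problem.}
Consider sets $E$ which agree with $E_0$ outside $\overline{B(3R/4)}$. In case (b), require also that $E\supset E_0$. Put $w(E)=|E^\p\setminus E_0^\p|-|E_0^\p\setminus E^\p|$. Define a convex function $q$ by
$$
q(0)=0,\qquad q'(w)=\alpha+\tfrac18\bigl(1+\tanh(w/\eta)\bigr),
$$
where $\alpha=0$ in case (a) and $\alpha=\frac14$ in case (b). We minimize $P(E)-q(w(E))$.

Applying \eqref{trace} to $E\triangle E_0$ gives $|E^\p\triangle E_0^\p|\le P(E)+\eta$. Since $0<q'<\frac12$, every $E$ which does at least as well as $E_0$ satisfies $P(E)\le\eta+\frac12(P(E)+\eta)$. Thus
\begin{equation}\label{small}
P(E)\le3\eta,\qquad|E^\p\triangle E_0^\p|\le4\eta .
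\end{equation}
The bound on $q'$ also gives lower semicontinuity, just as for $\cC_\mu$. So a minimizer $E$ exists. As $q$ lies above its tangent lines, $E$ also minimizes $\cC_\mu$ in the same class, where $\mu=q'(w(E))\in(\alpha,\alpha+\frac14)$.

In case (b) the constraint $E\supset E_0$ can be dropped locally. Indeed, let $G$ differ from $E$ in a small neighborhood of a point of $B(3R/4)$. Since $E_0$ locally minimizes $\cC_{\mu_0}$ and $\mu>\mu_0$, we have $\cC_\mu(G\cap E_0)\ge\cC_\mu(E_0)$. Therefore
$$
\cC_\mu(G)\ge\cC_\mu(G\cup E_0)+\cC_\mu(G\cap E_0)-\cC_\mu(E_0)\ge\cC_\mu(E).
$$

In both cases, then, $E$ is bounded in $B(3R/4)$ by a smooth minimal surface $F$ with constant contact angle $\theta$. Outward variations are admissible, and one with normal speed $f$ changes $w$ at the rate $\int_{\p F}f/\sin\theta$. By \eqref{small} we have $q''(w(E))\ge c/\eta$. Using \eqref{second} and $S\ge0$, we obtain
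\begin{equation}\label{gain}
Q(f)\ge\frac c\eta\Bigl(\int_{\p F}f\Bigr)^2
\end{equation}
for all Lipschitz $f\ge0$ with compact support in $F\cap B(3R/4)$.

\smallskip
\emph{Step 2: the boundary curves are short.}
Throughout we apply Lemma 1 with $\rho=R/10$. Let $X$ be an arc of $\p F$, of length at most $R/10$, which meets $\overline{D(R/4)}$. Lemma 1, \eqref{small} and \eqref{gain} give $c|X|^2/\eta\le2\pi+C\gamma$. Hence each of the finitely many components of $\p F$ meeting $\overline{D(R/4)}$ is a closed curve of length at most $C\sqrt\gamma R$. We call these the \emph{short curves}. Each bounds a closed disk in $D(R/3)$, and the maximal such disks are disjoint.

Any two points of $D(R/7)$ outside the maximal disks can be joined without crossing $\p F$: follow the straight segment, and go around the disks that it meets. So these points are either all wet or all dry. In case (b) they are wet, provided $C\sqrt\gamma<1/n$. This is because $E^\p\supset E_0^\p$ contains a connected set of diameter $R/n$ near $x$, which fits in no maximal disk.

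By \eqref{small}, the points of the opposite kind occupy an area of at least $cR^2$ in $D(R/8)$. We conclude that the maximal disks $D_1,\dots,D_l$ which meet $D(R/8)$ satisfy
\begin{equation}\label{holes}
\sum_i|D_i|\ge cR^2 .
\end{equation}
In case (b), each $D_i$ is dry just inside its boundary.

\smallskip
\emph{Step 3: choosing one curve.}
Let $F_i$ be the component of $F\cap B(R/2)$ which contains $\p D_i$. No $F_i$ contains three short curves. Otherwise we could join them by arcs in $F_i$, and Lemma 1 would give $Q(f)\le-2\pi+C\gamma<0$, contrary to \eqref{gain}. Thus $\sum_i|F_i|\le6\eta$. By \eqref{holes} there is an index, say $i=1$, with
\begin{equation}\label{pick}
|F_1|\le C\gamma|D_1|\le C\gamma d^2,\qquad d:=\operatorname{diam}D_1\le C\sqrt\gamma R .
\end{equation}
Fix $n$ so large that \eqref{pick} gives $|F_1|\le\gamma(nd)^2$. Put $R'=nd$, which is at most $R/10$ for small $\gamma$. Choose $x'\in\p D_1$, and let $B'\subset B(R/4)$ and $D'\subset D(R/4)$ be the ball and the disk of radius $R'$ about $x'$. Let $F'$ be the component of $F\cap B'$ which contains $\p D_1$.

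We assert that $\p F'\cap D'=\p D_1$. If not, then $F'$ meets a second short curve. Let $X$ consist of the two curves and an arc in $F'$ joining them. The $\rho$-neighborhood of $X$ in $F$ lies in $F_1$. So Lemma 1 with $m=2$, together with \eqref{gain} and \eqref{pick}, gives
$$
\frac{c\,d^2}{\gamma R^2}\le Q(f)\le\frac{C\gamma d^2}{R^2},
$$
which is false for small $\gamma$.

\smallskip
\emph{Step 4: the new thin set.}
Pass to the cover of $B'$ dual to $F'$. Lift $D'$, and take the lift of $F'$ through the lifted curve $\p D_1$. Let $E_0'$ be the side of this surface which wets the lift of $D_1$, and restrict to the ball of radius $R'$ about the lift of $x'$. Then $P(E_0')\le|F_1|\le\gamma R'^2$. The wet part of the lift of $D'$ is exactly the lift of $D_1$, which has diameter $R'/n$.

Near its boundary, $E_0'$ is a copy of $E$ or of the complement of $E$. So it locally minimizes $\cC_\mu$ or $\cC_{-\mu}$. In case (a) we have $\pm\mu\in(-\frac14,\frac14)$. In case (b) it is the complement that occurs, by Step 2, and $-\mu\in(-\frac12,-\frac14)$. Thus $E_0'$ is thin of type (b), and the claim is proved.

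\smallskip
Iterating the claim, we obtain thin sets of type (b) in balls whose radii $R$ tend to zero and whose centers project to a convergent sequence in $\Si$. Near the limit point, $t$ is smooth with bounded Hessian. Take a ball far along the sequence. Let $F_0$ be the minimal surface bounding its thin set, and $\theta_0$ the contact angle, so that $\sin\theta_0\ge\frac12$. Let $\zeta$ be a cutoff function with compact support in the ball, with $\zeta=1$ on $B(R/2)$ and $|\nabla\zeta|\le C/R$. The first variation formula for the field $\zeta\nabla t$ gives
$$
\frac Rn\le\sin\theta_0\int_{\p F_0}\zeta=\Bigl|\int_{F_0}\operatorname{div}_{F_0}(\zeta\nabla t)\Bigr|\le\frac CR|F_0|\le C\gamma R .
$$
For small $\gamma$ this is a contradiction.
\end{proof}

We next construct the barrier. The conformal perturbation is of the kind used in \cite{Liu,CEM}, although we need no information about its scalar curvature.

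\begin{lemma}
Assume {\rm(H)} or {\rm(I)}. There is $\eps_1>0$ such that for every $\eta>0$ one can find a connected manifold with boundary $W$, and a local isometry $W\to N$, with the following properties.
\begin{enumerate}
\item[(i)] $\Si$ is a component of $\p W$. The distance $s$ from $\Si$ in $W$ is less than $\eps_1$, and bounded subsets of $\{s\le\eps_1/2\}$ have compact closure.
\item[(ii)] $\p W$ has mean curvature $H_W\ge0$ with respect to the outward normal.
\item[(iii)] In normal coordinates along $\Si$, $W$ contains a slab $\{|z|\le1,\ 0\le t\le u\}$ whose top lies in $\p W$. Here $u$ is a smooth function with $0<u<\eta$, and the annulus $F_0=\{z=0,\ 0\le t\le u\}$ has area less than $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p\in\Si$ with $z(p)=0$. Choose $\tau$ so that the normal exponential map embeds the box $\{|z|\le3,\ 0\le t\le\tau\}$ in $N\setminus\Si^-$. Choose $\eps_1$ so that the ball of radius $2\eps_1$ about $p$ lies in the part $\{|z|<1,\ t<\tau\}$ of the box.

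For small $r$, let $U$ be the open ball of radius $3r$ centered at height $2r$ above $p$. Let $\varphi$ be a smooth function of the distance to the center of $U$ which vanishes outside $U$ and has negative derivative on $(0,3r)$. Put $g_\delta=e^{-\delta\varphi}g$ for $\delta>0$. A surface with unit normal $\nu$ and mean curvature $H$ has $g_\delta$-mean curvature
\begin{equation}\label{conf}
e^{\delta\varphi/2}(H-\delta\,\p_\nu\varphi).
\end{equation}
Since $\p_t\varphi>0$ on $\Si\cap U$, the manifold $(N,g_\delta)$ is mean convex along $\Si$, and strictly so on $\Si\cap U$.

Exhaust $N$ by compact domains $N_j$ whose boundaries contain the annuli $\Si_j=\Si\cap\{|z|\le j\}$. If $\Si^-$ is present, make it strictly mean convex in $N_j$ by multiplying the metric by a factor $\ge1$, supported near $\Si^-$, which tends smoothly to $1$ as $j\to\infty$. Now minimize area among the surfaces in $N_j$ with boundary $\p\Si_j$ which are homologous to $\Si_j$, in case (H), or isotopic to it, in case (I).

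A minimizing sequence subconverges to a varifold which minimizes area to first order in $N_j$ away from $\p\Si_j$. In the interior of $N_j$ this varifold is a smooth embedded stable minimal surface $A_j$, possibly with multiplicity. In case (H) this is the standard regularity theory. In case (I) it is the theorem of Meeks, Simon and Yau \cite{MSY}, in the local form given in \cite{CD}, Section 7. By the maximum principle (\cite{W}, Theorem 4), such a varifold cannot touch a connected mean convex part of the boundary unless that part is minimal. So its support avoids $\Si^-$ and the interior of $\Si_j$. Moreover $A_j$ meets $U$. For the infimum is at most $|\Si_j|_{g_\delta}<|\Si_j|_g$, every competitor has $g$-area at least $|\Si_j|_g$, and the metric has been decreased only in $U$.

Stable minimal surfaces have locally bounded curvature \cite{S}. Hence the $A_j$ subconverge to a $g_\delta$-minimal lamination $\cL_\delta$ of $N$ which meets $\overline U$. It is disjoint from $\Si$ by the maximum principle, since $\Si$ is not $g_\delta$-minimal. As $\delta\to0$ along a sequence, $\cL_\delta$ converges to a $g$-minimal lamination $\cL_0$ which meets $\overline U$. Either $\cL_0$ is disjoint from $\Si$, or it has $\Si$ as a leaf. In the first case put $\cL=\cL_0$. In the second put $\cL=\cL_\delta$, with $\delta$ very small depending on $r$.

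The curvature bounds for $\cL$ are independent of $r$. By the maximum principle, any limit of these laminations as $r\to0$ has $\Si$ as a leaf. Also, leaves at small height in the box are locally graphs with small slope, and they do not cross. It follows that, for small $r$, the lowest points of $\cL$ over $\{|z|\le2\}$ form a smooth graph $t=u>0$, and that $u\to0$ in $C^1$ as $r\to0$. In the first case this graph is $g$-minimal. In the second case $u\to0$ in $C^1$ already as $\delta\to0$ with $r$ fixed. So for small $\delta$ the upward normal satisfies $\p_\nu\varphi\ge0$, and \eqref{conf} shows that the graph has $H\ge0$.

Take the component of $N\setminus(\cL\cup\Si^-)$ which contains $\Si$, and complete it in its path metric over $N$. In a lamination chart this attaches to each complementary slab its two bounding graphs. The result is a smooth manifold whose boundary consists of $\Si$ and of covers of leaves or of parts of $\Si^-$. Let $W$ be the subset on which $s<\eps_1$. Properties (i) and (iii) hold for small $r$. The boundary of $W$ is $g$-minimal except over $U$. A path in $W$ of length less than $\eps_1$ from $\Si$ to a point over $U$ stays in the box, and hence below the graph of $u$. So the boundary points over $U$ lie on $\Si$ or on that graph. This proves (ii).
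\end{proof}

\begin{proof}[Proof of Theorem 1]
We first show that $N$ splits along $\Si$ up to some positive height. We use Gromov's $\mu$-bubbles \cite{G}, with free boundary as in \cite{CL}, and pass to a limit in the manner of Zhu \cite{Z}.

Take $W$ from Lemma 4, with $\eta$ small depending on $\eps_1$ and $R_0$. Let $\widetilde W$ be the cover of $W$ dual to $F_0$. The cylinder $\Si$ lifts to $\widetilde W$. Fix a lift, still called $\Si$, and the lift of $F_0$ which meets it. The latter bounds a set $E_0$ with $E_0^\p\cap\Si=\{z<0\}$.

By smoothing the signed distance from $\p E_0$, we get a function $d$ with $|\nabla d|\le2$ which is negative inside $E_0$ and positive outside. It is proper on $\{s\le\eps_1/2\}$, by (i) and because distinct lifts of $F_0$ are a definite distance apart. Let $\sigma$ be a smooth function with $|\nabla\sigma|\le2$ and $|\sigma-s|\le\eps_1/100$.

For small $\kappa>0$ put $L=8/\kappa$. Let $h_\kappa$ be an odd increasing function on $(-L,L)$ which equals $8/(L-d)$ for $d\ge1$, and whose derivatives of each order are $O(\kappa)$ on $[-1,1]$. Let $\beta$ be a nondecreasing function which vanishes for $\sigma\le\eps_1/8$ and equals $8/(\eps_1/3-\sigma)$ near $\eps_1/3$. On $\Omega=\{|d|<L,\ \sigma<\eps_1/3\}$ define
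$$
h=-h_\kappa(d)-\operatorname{sign}(d)\,\beta(\sigma).
$$
This function is smooth, because $\beta$ vanishes near $\p E_0$. We have $h^2\ge h_\kappa^2+\beta^2$, and $h_\kappa'=h_\kappa^2/8$ for $|d|\ge1$. Hence, for some $\Lambda\ge1$ depending only on $\eps_1$,
\begin{equation}\label{h}
\tfrac12h^2-|\nabla h|\ \begin{cases}\ \ge-\Lambda&\text{on $\Omega$},\\ \ \ge-C\kappa&\text{where $\sigma<\eps_1/8$},\\ \ >0&\text{where $\sigma<\eps_1/8$ and $|d|\ge1$}.\end{cases}
\end{equation}

Let $E_\kappa$ minimize $P(E)+\int_{E\triangle E_0}|h|$ among sets with $E\triangle E_0\subset\Omega$. Then $P(E_\kappa)\le\eta$. The set $E_\kappa\triangle E_0$ has compact closure in $\Omega$. To see this, let $V(\ell)$ be the volume of its part in $\{d>\ell\}$. Comparison with the set obtained by removing this part gives $h_\kappa(\ell)V\le-2V'$, so $V=O((L-\ell)^4)$. With the isoperimetric inequality, the same comparison gives $(V^{1/3})'\le-c_1<0$ as long as $V>0$. So $V$ vanishes before $\ell=L$. The same argument applies to $-d$ and to $\sigma$.

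Thus $E_\kappa$ is bounded by a compact smooth embedded surface of mean curvature $h$, which meets $\p\widetilde W$ orthogonally (see \cite{GJ,CL}). The wet part of $\Si$ agrees with $\{z<0\}$ outside a compact set. So some component $F_\kappa$ of this surface has an essential boundary circle $\Gamma\subset\Si$. By the Gauss equation, stability reads
\begin{equation}\label{stab}
I_\kappa(f,f):=Q(f)-\int_{F_\kappa}\Bigl(\tfrac12(S+|A|^2+h^2)+\p_\nu h\Bigr)f^2-\int_{\p F_\kappa}H_Wf^2\ge0 .
\end{equation}
Taking $f=1$ gives $2\pi\chi(F_\kappa)\ge-\Lambda\eta>-2\pi$, so $F_\kappa$ is a disk or an annulus. A disk would project to a disk in $N$ of area at most $\eta$ with boundary $\Gamma$. This is excluded by Lemma 3 in case (H), and by incompressibility in case (I).

Therefore $F_\kappa$ is an annulus. By Lemma 2 it lies in $\{s\le C\sqrt\eta\}$, which is well inside $O=\{\sigma<\eps_1/8\}$. Take $f=1$ again in \eqref{stab}, now with $Q(1)=0$, and use \eqref{h}. We find that $F_\kappa$ meets $\{|d|\le1\}$, and that
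\begin{equation}\label{defect}
I_\kappa(1,1)+\frac12\int_{F_\kappa}(S+|A|^2)+\int_{\p F_\kappa}H_W\le C\kappa\eta .
\end{equation}

Let $\kappa\to0$ with $W$ fixed. On compact subsets of $O$ we have $h\to0$ smoothly. So a subsequence of the $E_\kappa$ converges to a set which minimizes perimeter in $O$ with respect to compactly supported changes. The boundaries converge smoothly and with multiplicity one, up to $\p\widetilde W$. Let $G$ be the component of the limiting boundary through a limit of points of $F_\kappa\cap\{|d|\le1\}$. Then $G\subset\{s\le C\sqrt\eta\}$, so $G$ is complete, and $|G|\le\eta$. As a component of a minimizing boundary, $G$ minimizes area in its homology class in $O$ relative to $\p\widetilde W$.

By \eqref{defect}, $S$ and $A$ vanish on $G$, and $H_W$ vanishes on $\p G$. Since $I_\kappa$ is nonnegative, $I_\kappa(1,f)^2\le I_\kappa(1,1)I_\kappa(f,f)$. In the limit this gives $\int_GKf+\int_{\p G}kf=0$ for every compactly supported $f$. So $G$ is flat with geodesic boundary. Being complete and of finite area, it is compact, and hence it is the smooth limit of the whole annuli $F_\kappa$. Its essential boundary circle on $\Si$ is a geodesic, and so is a circle $z=z_0$. Consequently $G$ is made up of the normal segments of length $b=|G|$ issuing from that circle.

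We now use a theorem of Ambrozio (\cite{A}, Theorem 7): in a $3$-manifold with $S\ge0$ and mean convex boundary, a two-sided, properly embedded, locally area minimizing free boundary annulus is flat and has a neighborhood isometric to its product with an interval.

Let $J$ be the set of $z_1$ for which the normal segments of length $b$ from the circle $z=z_1$ form an embedded, flat, totally geodesic free boundary annulus homologous to $G$ in $O$. Each such annulus has area $b$, and is therefore minimizing. By Ambrozio's theorem, $J$ is open. It is also closed. Indeed, a limit of these annuli is a totally geodesic immersed annulus, and its interior misses $\p\widetilde W$ by the maximum principle. As a limit of embedded annuli with one boundary circle embedded, it is either embedded or a double cover of a M\"obius band. The second alternative would make $G$ null-homologous, which is impossible since $G$ is minimizing.

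So $J=\R$. Hence the normal exponential map $\Phi$ of $\Si$ in $N$ is a local isometry on the product $\Si\times[0,b]$. By lifting shortest paths to $\Si$, we see that it is injective on $\Si\times[0,b/2)$.

\smallskip
It remains to extend the splitting to height $\eps$. Let $T\le\eps$ be maximal such that $\Phi$ embeds $\Si\times[0,T)$ isometrically in $N\setminus\Si^-$, and suppose $T<\eps$. The image is $\{t<T\}$, and $\Phi$ extends to a proper local isometry on $\Si\times[0,T]$.

Suppose first that $\Phi(\Si\times\{T\})$ touches itself or $\Si^-$. The two sheets are tangent and totally geodesic, so they coincide near the point of contact. The set of contact points is thus open and closed in $\Si\times\{T\}$. It follows that $N=\Phi(\Si\times[0,T])$, and $N$ is flat.

Otherwise $N'=\{T\le t<\eps\}$ is a manifold with boundary, and $\Si'=\{t=T\}$ is a properly embedded, flat, totally geodesic cylinder. Any compactly supported competitor for $\Si'$ in $N'$ can be joined to $\Si$ through the flat slab, by two linear graphs over $z$-intervals of length $\ell$. This adds at most $T^2/\ell$ to the area, and $\ell$ is arbitrary. So $(N',\Si')$ satisfies \eqref{trace} in case (H). In case (I), $\Si'$ is incompressible and of least area in its isotopy class in $N'$. These are the only forms in which (H) and (I) were used above. Hence $N'$ splits along $\Si'$ up to a positive height, contrary to the maximality of $T$.

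Thus $N$ is flat. The images of the two sides cover $V_\eps$, and the theorem follows.
\end{proof}

The global form of the result is the following.

\begin{theorem}
Let $M$ be a complete connected oriented $3$-manifold with $S\ge0$, and let $\Si\subset M$ be a properly embedded cylinder. Suppose that $\Si$ is of least area in its homology class, or that it is incompressible and of least area in its isotopy class. Then $M$ is flat, and up to scaling it is isometrically covered by $S^1\times\R^2$.
\end{theorem}

\begin{proof}
Theorem 1 with $\eps=\infty$ shows that $M$ is flat. Since $\Si$ is totally geodesic, its normal exponential map is a local isometry from the complete product $\Si\times\R$ to $M$. It is therefore a covering map.
\end{proof}

We close with three remarks.

\smallskip\noindent
1. Neither hypothesis of Theorem 1 can be weakened to stability. This is shown by the cylinder in $S^2\times\R$ described after the theorem, and also by the example in \cite{CG}, Remark 4. In the latter example $S^2$ is flattened near its equator, so the cylinder satisfies (H) for small $\eps$ although $M$ is not flat. Thus the conclusion need not hold beyond $V_\eps$.

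\smallskip\noindent
2. We have not decided the case of a \emph{compressible} cylinder which is of least area only in its isotopy class. Incompressibility enters the proof once, to exclude a disk of arbitrarily small area. The metric is therefore flat near such a cylinder unless, in one of the two sides $N$, essential simple closed curves on $\Si$ bound immersed disks of arbitrarily small area. Our proof of Lemma 3 does not cover this situation, because \eqref{trace} is applied there to sets of uncontrolled topology.

\smallskip\noindent
3. The descent in Lemma 3 is local, and apart from the construction of the first thin set it does not use that $\Si$ is a cylinder. It is natural to ask whether Theorem 2 also holds for a homologically area minimizing \emph{flat plane}. Some condition on the plane is needed, as the product of a paraboloid with a line shows. We have not proved this, nor any version of Theorem 1 in higher dimensions.

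\end{document}
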